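\documentclass{amsart}

\usepackage[colorlinks]{hyperref}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Zee}{\mathbf{Z}}
\newcommand{\Que}{\mathbf{Q}}
\newcommand{\Zhat}{\widehat{\Zee}}
\newcommand{\Khat}{\widehat{K}}
\newcommand{\gotha}{\mathfrak{a}}
\newcommand{\gothp}{\mathfrak{p}}
\newcommand{\gothq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

\title[Nilpotent class field theory for number fields]
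{Nilpotent class field theory for number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Class field theory describes the first quotient $A_K$ of the lower central
series of the absolute Galois group of a number field $K$, and a theorem of
Tate describes the second. In this paper, we describe \emph{all} of the
successive quotients, together with the Lie ring that they form, in terms of
idele classes, local roots of unity and Hilbert symbols. The description is
valid at every prime $p$ for which $K$ has no $p$-th root of unity other
than~$1$, and at the remaining primes under a local condition. As an
application, we show that imaginary quadratic fields with minimal absolute
abelian Galois group can share not only $A_K$, but the entire Lie ring.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:intro}
By the theorem of Neukirch and Uchida \cite[Chapter XII, \S2]{NSW}, a number
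field $K$ is determined by its absolute Galois group $G_K$. Much smaller
quotients suffice. Sa\"\i di and Tamagawa \cite{ST} proved this for the maximal
$3$-step solvable quotient. Shimizu \cite{Shimizu} recently proved it for the
maximal pronilpotent quotient under the weak $2$-adic Schanuel conjecture, and
announced an unconditional proof.

The maximal abelian quotient $A_K$, which class field theory allows us to
compute, does not determine $K$. This was found by Onabe \cite{Onabe}.
Angelakis and Stevenhagen \cite{AS} showed that many imaginary quadratic fields
have the same \emph{minimal} group
$A_K\cong\Zhat^2\times\prod_{n\ge1}\Zee/n\Zee$, and conjectured that
infinitely many do.

One passes from the abelian to the pronilpotent quotient along the lower
central series $\gamma_1=G_K$, $\gamma_{k+1}=\overline{[G_K,\gamma_k]}$. Its
successive quotients form a graded Lie ring
$$
L(G_K)=\bigoplus_{k\ge1}\gamma_k/\gamma_{k+1}
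$$
that is generated by $A_K$. \emph{Nilpotent class field theory} asks for the
relations. Koch, Kukkuk and Labute \cite{KKL} developed such a theory for local
fields. For number fields, we know of a complete answer in degree $2$ only,
where a theorem of Tate yields $\gamma_2/\gamma_3=\bigwedge^2A_K$; see
\cite{Miyake}. Koymans and Pagano \cite{KP} used this to find five imaginary
quadratic fields with isomorphic groups $G_K/\gamma_3$. They asked whether
arbitrary nilpotency class can be treated, and pointed out that from class $3$
on, one meets invariants of primes that the Chebotarev density theorem does not
control.

In this paper, we compute $L(G_K)$ in all degrees. We work one prime $p$ at a
time, and write $A$ for the $p$-part of $A_K$. Each noncomplex completion $K_v$
that contains $q_v>1$ roots of unity of $p$-power order provides an element
$x_v\in A$, coming from a generator of these roots of unity, and a tensor
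$\rho_v\in A\otimes A$, coming from the Hilbert symbol. Our main result
(Theorem~\ref{thm:main}) identifies the $p$-part of $L(G_K)$ with the Lie ring
generated by $A$ in the tensor algebra of $A$ modulo the relations
$$
\frac{q}{q_v}\,\rho_v\otimes t\otimes x_w=\frac{q}{q_w}\,x_v\otimes t\otimes\rho_w,
\qquad q=\max(q_v,q_w),
$$
where $t$ ranges over all tensors. This quotient algebra is itself the graded
group ring of the maximal pro-$p$ quotient of $G_K$. The result holds for every
$K$ that does not contain $\mu_p$, and under a local condition at $p$ for those
that do. No hypothesis on class groups or units is needed. For instance, we
obtain all of $L(G_K)$ for every field of odd discriminant and degree at least
$3$ in which $\pm1$ are the only roots of unity.

It follows that the higher invariants of primes play no role in the Lie ring:
It is determined by $G_K/\gamma_3$ (Corollary~\ref{cor:classtwo}). We also show
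that Onabe's phenomenon persists in all degrees (Theorem~\ref{thm:onabe}). The
fields
$$
\Que(\sqrt{-7}),\quad \Que(\sqrt{-23}),\quad \Que(\sqrt{-71}),\quad
\Que(\sqrt{-103}),
$$
of class numbers $1$, $3$, $7$ and $5$, have isomorphic Lie rings $L(G_K)$.
We do not prove that the groups $G_K/\gamma_k$ themselves are isomorphic, and we
do not prove the conjecture of Angelakis and Stevenhagen. Our local condition
excludes $p=2$ for some fields, among them $\Que$ and the five fields of
\cite{KP}.

The analogous questions for the lower $p$-central and Zassenhaus filtrations
are the subject of Labute's theory of mild groups \cite{Labute} and of
Positselski's Koszulity theorem \cite{Positselski}. There, multiplication by
$p$ has a uniform effect on the filtration. In our case it does not, as the
numbers $q_v$ are unbounded. We deal with this in Sections~\ref{S:groupring}
and~\ref{S:relations} by using a whole interval of weightings of the group
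ring, and a single basis that is compatible with all of them. The arithmetic
input in Section~\ref{S:finding} refines Schmidt's method \cite{Schmidt} of
adding primes until a cup product becomes surjective. The final section uses
the back-and-forth method introduced into this subject in~\cite{KP}.

\section{Galois groups as graded rings}
\label{S:graded}
Fix a prime $p$. For a pro-$p$-group $G$, let $I$ be the augmentation ideal of
$\Zee_p[[G]]$, and put
$$
\gr G=\bigoplus_{k\ge0}I^k/I^{k+1}.
$$
All subgroups, ideals and powers of ideals are taken to be closed, and all
tensor products are completed. We write $A=G^\ab=I/I^2$ additively. Its tensor
algebra $T(A)=\bigoplus_kA^{\otimes k}$ admits a surjection
$$
\kappa\colon T(A)\longrightarrow\gr G.
$$
The map $g\mapsto g-1$ induces a homomorphism $L(G)\to\gr G$ onto the Lie ring
generated by $A$. It is injective if we have $G\cap(1+I^k)=\gamma_k(G)$ for
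all~$k$.

Now let $G$ be the Galois group of the maximal pro-$p$-extension of a number
field~$K$, so that $L(G)$ is the $p$-part of $L(G_K)$. For a place $v$, we let
$G_v$ be the corresponding group for $K_v$. We identify $A_v=G_v^\ab$ with the
pro-$p$-completion of~$K_v^*$, and use the same symbol for an element of $A_v$
and its image in~$A$. Let $P$ be the set of noncomplex places $v$ with
$\mu_p\subset K_v$. For $v\in P$, the torsion subgroup of $A_v$ is cyclic of
order $q_v>1$. We choose a generator $x_v$ and a lift $\tau_v\in G_v$. Then
$q_v(\tau_v-1)$ lies in the square of the augmentation ideal $I_v$ of~$G_v$,
and we let $\rho_v\in A_v\otimes A_v$ be the tensor with
$$
q_v(\tau_v-1)\equiv\kappa(\rho_v)\bmod I_v^3.
$$
The group $G_v$ has a minimal presentation with a single relation, which is
$\tau_v^{q_v}$ times a product of commutators \cite[Chapter VII, \S5]{NSW}.
This implies that $A_v\otimes A_v\to I_v^2/I_v^3$ is bijective, and that
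$\rho_v$ modulo $q_v$ depends only on $x_v$.

As an example, take a finite place $v\nmid p$ in $P$. We call such places
\emph{tame}. The norm of $v$ is $Nv=1+c_vq_v$ with $c_v$ prime to $p$, and the
relation reads $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{Nv}$ for a Frobenius
element $\sigma_v$. If $s_v\in A_v$ is the class of $\sigma_v$, expanding this
relation modulo $I_v^3$ gives
\begin{equation}
\label{eq:tame}
\rho_v=c_v^{-1}(s_v\otimes x_v-x_v\otimes s_v)+\binom{q_v}{2}x_v\otimes x_v.
\end{equation}
At a real place, we have $p=2$ and $\rho_v=x_v\otimes x_v$. In general, $\rho_v$
modulo $q_v$ is, up to a unit, the tensor dual to the cup product on
$H^1(G_v,\Zee/q_v\Zee)$, that is, to the $q_v$-th power Hilbert symbol
\cite[(3.9.13)]{NSW}.

Let $J\subset T(A)$ be the ideal generated by the elements
\begin{equation}
\label{eq:relation}
\frac{q}{q_v}\,\rho_v\otimes t\otimes x_w-\frac{q}{q_w}\,x_v\otimes t\otimes\rho_w,
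\qquad q=\max(q_v,q_w),
\end{equation}
for $v,w\in P$ and $t\in A^{\otimes k}$, $k\ge0$. The case $v=w$ is included.
If $\tilde t\in I^k$ lifts $\kappa(t)$, then $\kappa$ maps both terms of
\eqref{eq:relation} to the class of $q(\tau_v-1)\tilde t(\tau_w-1)$. So we have
$J\subset\ker\kappa$.

As in the Grunwald-Wang theorem, a special case arises from the cyclotomic
tower. Call a place $v\mid p$ \emph{undecomposed} if it has a unique extension
to $K(\mu_{p^\infty})$. We say that $K$ is \emph{ordinary at $p$} if either
$\mu_p\not\subset K$, or $K$ has an undecomposed place $v_0\mid p$. For $p=2$
and $i\notin K$, we require in addition that $[K_{v_0}:\Que_2]$ is at least
$3$, or that there is a second undecomposed place over $2$. Unramified places
over~$2$ are undecomposed, so a field of odd discriminant is ordinary at $2$
unless it is $\Que$ or a quadratic field in which $2$ is inert.

\begin{theorem}
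\label{thm:main}
Let $K$ be a number field that is ordinary at $p$, and $G$ the Galois group of
its maximal pro-$p$-extension. Then we have
$$
\gr G=T(A)/J\qquad\text{and}\qquad G\cap(1+I^k)=\gamma_k(G)\quad\text{for all }k\ge1.
$$
In particular, $L(G)$ is the closed Lie subring of $T(A)/J$ generated by $A$.
For $\mu_p\subset K$, the ideal $J$ is generated by the elements
\eqref{eq:relation} with $v,w\ne v_0$.
\end{theorem}

The proof occupies the next three sections.

\begin{corollary}
\label{cor:classtwo}
Let $K$ and $K'$ be ordinary at $p$, with groups $G$ and $G'$. Then every
isomorphism $G/\gamma_3(G)\to G'/\gamma_3(G')$ induces isomorphisms
$\gr G\to\gr G'$ and $L(G)\to L(G')$.
\end{corollary}

\begin{proof}
The ring $\Zee_p[[G]]/I^3$ depends only on $G/\gamma_3(G)$. Take a power $q$ of
$p$, elements $\tilde x,\tilde y\in I/I^3$ with images $x,y\in A$, and tensors
$b,b'\in A\otimes A$ with $\kappa(b)=q\tilde x$ and $\kappa(b')=q\tilde y$. The
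elements $b\otimes t\otimes y-x\otimes t\otimes b'$ obtained in this way lie in
$\ker\kappa$, and they include the elements \eqref{eq:relation}. Thus they
generate $J=\ker\kappa$.
\end{proof}

\section{Structure of the group ring}
\label{S:groupring}
This section and the next contain no number theory. We fix a power $Q=p^N>1$,
and a finite ordered set $X$ of \emph{letters} that is a disjoint union
$$
X=U\cup V\cup D,\qquad\text{with } U<V<D.
$$
Let $F$ be the free pro-$p$-group on generators $g_x$ for $x\in X$. We identify
$\Zee_p[[F]]$ with the ring $R=\Zee_p\langle\langle X\rangle\rangle$ of
noncommutative power series by putting $g_x=1+x$. A \emph{term} is a product
$am$ of a nonzero $a\in\Zee_p$ and a word $m$, of length $|m|\ge0$.

The letters in $D$ are called \emph{marked}. Each of them comes with a number
$q_x=p^{n_x}$, where $1\le n_x\le N$, and with a relation $r_x\in F$ of one of
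three types:
\begin{itemize}
\item \emph{tame}: $r_x=\sigma_xg_x\sigma_x^{-1}g_x^{-1-c_xq_x}$, with
$\sigma_x\in F$ and $c_x\in\Zee_p^*$;
\item \emph{real}: $r_x=g_x^2$, and $q_x=2$;
\item \emph{wild}: $r_x\in g_x^{q_x}[F,F]$.
\end{itemize}
We also allow finitely many \emph{auxiliary} relations in $F^Q[F,F]$. Let
$\Gamma$ be the group with these generators and relations. We call the
presentation \emph{adapted} if the following conditions hold.
\begin{enumerate}
\item[(A1)] For every tame letter $x$, some letter of $U$ has a unit coefficient
in the linear part of $\sigma_x$.
\item[(A2)] Modulo $p$, the wild and auxiliary relations have coefficient $0$ at
the words in $UU$, and their vectors of coefficients at the words in $UV$ are
linearly independent.
\end{enumerate}
We assume that this is the case. The kernel $\gotha$ of $R\to\Zee_p[[\Gamma]]$
is generated by the series $r-1$ for the auxiliary relations $r$, and by the
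series
$$
f_x=\begin{cases}
c_x^{-1}\bigl(g_x^{1+c_xq_x}-\sigma_xg_x\sigma_x^{-1}\bigr)&\text{for $x$ tame},\\
r_x-1&\text{for $x$ real or wild}.
\end{cases}
$$
We have
\begin{equation}
\label{eq:fx}
f_x=q_xx-\rho_x+(\text{terms of length}\ge3)
\end{equation}
with $\rho_x$ homogeneous of length $2$. If $x$ is tame or real, then every term
of $f_x$ contains the letter $x$.

By \eqref{eq:fx}, a marked letter $x$ in a term can absorb a factor $q_x$ of the
coefficient in exchange for one step in the $I$-adic filtration. A tame or real
letter can do so repeatedly. To keep track of this, we define an
\emph{allocation} for a term $ax_1\cdots x_l$ as a vector $j=(j_0,\dots,j_l)$ of
nonnegative integers, with $j_i=0$ if $x_i$ is unmarked and $j_i\le1$ if $x_i$
is wild, that satisfies
$$
\cost(j)=Nj_0+\sum_{i=1}^ln_{x_i}j_i\le\ord_p(a).
$$
Its \emph{degree} is $l+j_0+\dots+j_l$. Let $R_k$ be the set of series in which
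every term has an allocation of degree at least $k$. It is an open ideal that
contains all words of length at least $k$, and we have $R_kR_l\subset R_{k+l}$.

There is a second description of $R_k$. For real $\eps\in[1/N,1]$, give the
letters the weights
$$
\wt_\eps(x)=\begin{cases}
1+\max(0,1-\eps n_x)&\text{if $x$ is wild},\\
\infty&\text{if $x$ is tame or real and $\eps n_x<1$},\\
1&\text{otherwise}.
\end{cases}
$$
Put $\wt_\eps(ax_1\cdots x_l)=\eps\ord_p(a)+\sum_i\wt_\eps(x_i)$, and let the
weight of a series be the infimum of the weights of its terms.

\begin{lemma}
\label{lem:weights}
A series $z$ is in $R_k$ if and only if we have $\wt_\eps(z)\ge k$ for all
$\eps\in[1/N,1]$.
\end{lemma}

\begin{proof}
We may take $z=ax_1\cdots x_l$. For any allocation $j$, we have
$\wt_\eps(x_i)\ge1+j_i(1-\eps n_{x_i})$ and $0\ge j_0(1-\eps N)$. Adding these
inequalities, we find that $\wt_\eps(z)$ is at least the degree of $j$.

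Conversely, let $e$ be the minimum of $N$ and the numbers $n_{x_i}$ for tame or
real~$x_i$. Let $e_1\le e_2\le\cdots$ be the list that has one entry $n_{x_i}$
for each wild $x_i$ with $n_{x_i}<e$, followed by infinitely many entries $e$.
Take the largest $h$ with $e_1+\dots+e_h\le\ord_p(a)$. Then $z$ has an
allocation of degree $l+h$, and for $\eps=1/e_{h+1}$ we have
$$
\wt_\eps(z)=\eps\ord_p(a)+l+\sum_{i=1}^h(1-\eps e_i)<l+h+1.
$$
So $\wt_\eps(z)\ge k$ implies $l+h\ge k$.
\end{proof}

We order terms $am$ first by increasing $\ord_p(a)+|m|$, then by
\emph{decreasing} length, then by increasing number of marked letters, and
finally lexicographically. This order is compatible with multiplication, and up
to units only finitely many terms precede a given one. We say that a series $f$
is \emph{led by} the word $m$ if $m$ has a unit coefficient in $f$, all other
terms of $f$ come later than $m$, and we have $\wt_\eps(f)\ge\wt_\eps(m)$ for
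all $\eps$. If $f$ and $f'$ are led by $m$ and $m'$, then $ff'$ is led by $mm'$.

\begin{lemma}
\label{lem:leading}
The ideal $\gotha$ is generated by series $f_i$ that are led by distinct
words~$m_i$ of length $2$. Each pair $(f_i,m_i)$ is of one of the following kinds:
\begin{enumerate}
\item $f_i$ is a unit times $f_x$ for a tame letter $x$, and $m_i\in Ux$;
\item $f_i=f_x$ for a real letter $x$, and $m_i=xx$;
\item $f_i$ is a $\Zee_p$-linear combination of the series $r-1$ for wild and
auxiliary relations $r$, and $m_i\in UV$.
\end{enumerate}
\end{lemma}

\begin{proof}
For tame $x$, the earliest term of $f_x$ is a unit times $yx$, where $y$ is the
first letter with a unit coefficient in $\sigma_x$. It is in $U$ by (A1). For
real $x$, the earliest term of $f_x=2x+xx$ is $xx$. In both cases, all terms
have infinite weight if $\eps n_x<1$. Otherwise, the earliest term has weight
$2$ and the others have weight at least $2$.

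The remaining series $r-1$ lie in $R_2$, and their linear parts are divisible
by~$p$. By (A2), Gaussian elimination modulo $p$ replaces them by series whose
earliest terms are distinct words in $UV$. These words have weight $2$ for all
$\eps$.
\end{proof}

We scale $f_i$ so that $m_i$ has coefficient $1$, and call a word \emph{normal}
if it does not contain any $m_i$ as a factor. We now attach to every word $m$ a
series $e_m$ that is led by~$m$. If $m$ is not normal, we write $m=m'm_im''$ with
$m'$ as short as possible, and put $e_m=m'f_im''$.

For normal words, we use Lyndon words \cite[Chapter~5]{Reutenauer}; compare
\cite{Efrat}. Every word is in a unique way a lexicographically nonincreasing
product $m=w_1\cdots w_r$ of Lyndon words. The last letter of a Lyndon word of
length at least $2$ is larger than its first letter. As every $m_i$ is either
strictly increasing or the square of a real letter, it follows that $m$ is
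normal if and only if all $w_i$ are normal and no real letter occurs twice in
the list $w_1,\dots,w_r$. The standard bracketing of a Lyndon word $w$ yields an
iterated commutator $[w]\in F$ of the generators. The lowest homogeneous part of
$[w]-1$ is a Lie polynomial, equal to $w$ plus a combination of
lexicographically later permutations of $w$. The identity
\begin{equation}
\label{eq:commutator}
ghg^{-1}h^{-1}-1=\bigl((g-1)(h-1)-(h-1)(g-1)\bigr)g^{-1}h^{-1}
\end{equation}
shows that each term of $[w]-1$ contains all letters of $w$, counted with
multiplicity. Thus $[w]-1$ is led by $w$, and for normal $m$ we can put
$$
e_m=([w_1]-1)\cdots([w_r]-1).
$$
The last part of the next lemma is a version of the diamond lemma
\cite{Bergman, Anick}.

\begin{lemma}
\label{lem:basis}
Every $z\in R$ can be written uniquely as $z=\sum_ma_me_m$ with $a_m\in\Zee_p$.
We have $z\in R_k$ if and only if all $a_mm$ are in $R_k$, and $z\in\gotha$ if
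and only if $a_m$ vanishes for all normal words $m$.
\end{lemma}

\begin{proof}
The expansion is obtained by repeatedly cancelling the earliest term $am$ of the
remainder against a multiple of $e_m$. It is unique because the earliest of the
terms $a_mm$ cannot cancel in the sum. As we have
$\wt_\eps(ae_m)\ge\wt_\eps(am)$, the statement on $R_k$ follows from
Lemma~\ref{lem:weights}.

It remains to show that each $m'f_im''$ lies in the closed span of the $e_m$
with $m$ not normal. Consider two occurrences of words $m_i$ and $m_j$ in a word
$m$. If they are disjoint, say $m=m'm_itm_jm''$, we have
$$
m'f_itm_jm''-m'm_itf_jm''=m'(f_i-m_i)tf_jm''-m'f_it(f_j-m_j)m''.
$$
The right hand side is a convergent sum of elements $at'f_ht''$ for which
$at'm_ht''$ comes later than $m$. If the occurrences are distinct but overlap,
then by Lemma~\ref{lem:leading} they form a factor $xxx$ with $x$ real, and the
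corresponding difference vanishes as we have $f_xx=xf_x$. So for $m=m'm_im''$,
the element $m'f_im''$ equals $e_m$ up to later elements of the same shape.
Repeating this for those elements, we obtain the result in the limit.
\end{proof}

\section{Relations and dimension subgroups}
\label{S:relations}
We keep the adapted presentation of $\Gamma$, and write $I$ for the augmentation
ideal of $\Zee_p[[\Gamma]]$. The two theorems of this section are the two halves
of Theorem~\ref{thm:main} at a finite level.

\begin{theorem}
\label{thm:relations}
Let $B$ be a graded ring with $QB=0$, and $\phi\colon\Zee_p\langle X\rangle\to B$
a homomorphism of graded rings. Suppose that $\phi$ kills
\begin{enumerate}
\item the elements $q_xx$ and $(Q/q_x)\rho_x$, for $x\in D$;
\item the elements $(q/q_x)\rho_xty-(q/q_y)xt\rho_y$ with $q=\max(q_x,q_y)$, for
$x,y\in D$ and all words $t$;
\item the quadratic parts of the auxiliary relations.
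\end{enumerate}
Then $\phi$ kills every homogeneous polynomial $z$ of length $k$ whose image in
$\Zee_p[[\Gamma]]$ lies in $I^{k+1}$.
\end{theorem}

\begin{proof}
We will extend $\phi$ from the polynomials of length $k$ to a linear map
$\phi_k\colon R_k\to B_k$ that kills both $R_{k+1}$ and $\gotha\cap R_k$. As $z$
lies in the sum of these two groups, this proves the theorem.

Put $x^{(0)}=x$ for every letter, and $x^{(1)}=\rho_x$ for $x\in D$. If $x$ is
tame or real, we can write $\rho_x=sx-xs'$ with linear forms $s$ and $s'$. We
then define $\partial_x(t)=st-ts'$ and $x^{(h)}=\partial_x^h(x)$. Note that we
have $x^{(h+1)}=\partial_x^h(\rho_x)$.

Let $am=ax_1\cdots x_l$ be a term in $R_k$. For $l>k$ we put $\phi_k(am)=0$.
Otherwise, we choose an allocation $j$ of degree exactly $k$, and put
$$
\phi_k(am)=\begin{cases}
\phi\bigl(ap^{-\cost(j)}x_1^{(j_1)}\cdots x_l^{(j_l)}\bigr)&\text{if }j_0=0,\\
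0&\text{if }j_0>0.
\end{cases}
$$
This does not depend on $j$. Indeed, order the positions $0,\dots,l$ that can
carry units by their cost per unit. By moving one unit at a time to an earlier
position, we can pass from any allocation to the one that fills the positions in
order. So it suffices to compare two allocations that arise from an allocation
$j$ by adding a unit at two different positions. We may assume $j_0=0$, and put
$b=ap^{-\cost(j)}$. If the two positions carry letters $x$ and $y$, then $b$ is
divisible by $q_x$ and $q_y$, and the difference has a factor of the form
$$
(b/q_x)\,\partial_x^h(\rho_x)\,t\,\partial_y^{h'}(y)
-(b/q_y)\,\partial_x^h(x)\,t\,\partial_y^{h'}(\rho_y).
$$
Here the exponent is $0$ for a wild letter. Expanding the operators, we see that
this is in the ideal generated by the elements in (2). If one position is $0$
and the other carries $x$, then $Q$ divides $b$, and the difference has a factor
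$(b/q_x)\partial_x^h(\rho_x)$, which is killed by (1).

Extending over the terms of a series, we obtain a linear map $\phi_k$. It kills
$R_{k+1}$: An allocation of degree $k$ that leaves room for another unit at a
letter $x$, or at position $0$, gives an element of the ideal generated by
$q_xx$, or by $Q$. By concatenating allocations, we now find
\begin{equation}
\label{eq:mult}
\phi_{k+l}(zz')=\phi_k(z)\phi_l(z')\qquad\text{for }z\in R_k,\ z'\in R_l.
\end{equation}

By Lemma~\ref{lem:basis}, the group $\gotha\cap R_k$ is spanned modulo $R_{k+1}$
by elements $am'f_im''$ for which $am'm_im''$ has an allocation of degree exactly
$k$. Split this allocation over the three factors, giving position $0$ to the
first. By \eqref{eq:mult}, it then suffices to show that $\phi_2(f_i)$ vanishes
in case (3) of Lemma~\ref{lem:leading}, and that $\phi_{h+2}(q_x^hf_x)$ vanishes
for $x$ tame or real and $h\ge0$. For a wild letter, \eqref{eq:fx} gives
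$\phi_2(f_x)=\phi(\rho_x)-\phi(\rho_x)=0$. For an auxiliary relation $r$, the
linear part is divisible by $Q$, so $\phi_2(r-1)$ vanishes by hypothesis (3).
For $x$ tame or real, the terms of $q_x^hf_x$ of length at least $3$ contain
$x$, so they lie in $R_{h+3}$, and we obtain
$$
\phi_{h+2}(q_x^hf_x)=\phi\bigl(x^{(h+1)}\bigr)-\phi\bigl(sx^{(h)}-x^{(h)}s'\bigr)=0.
$$
This finishes the proof.
\end{proof}

\begin{theorem}
\label{thm:dimension}
We have $\Gamma\cap(1+I^k)\subset\gamma_k(\Gamma)\,\Gamma^Q$ for all $k\ge1$.
\end{theorem}

\begin{proof}
Let $F_k$ be the closed subgroup $F\cap(1+R_k)$ of $F$. For $g\in F$ and
$a\in\Zee_p$, we have
\begin{equation}
\label{eq:power}
\wt_\eps(g^a-1)\ge\eps\ord_p(a)+\wt_\eps(g-1).
\end{equation}
This follows from the binomial expansion, using
$\ord_p\binom ai\ge\ord_p(a)-(i-1)$ and $\wt_\eps(g-1)\ge1\ge\eps$.

We first show that $\Gamma\cap(1+I^k)$ is contained in the image of $F_k$. Let
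$Z$ be the compact space of vectors $a=(a_w)$ indexed by the normal Lyndon words,
with $a_w\in\{0,1\}$ if $w$ is a real letter, and $a_w\in\Zee_p$ otherwise. The
product $g(a)=\prod_w[w]^{a_w}$, taken in decreasing order, converges in $F$. For
a normal word $m=\prod_ww^{i_w}$, the coefficient of $e_m$ in $g(a)$ is
$\prod_w\binom{a_w}{i_w}$. These functions on $Z$ are linearly independent
modulo $p$. On the other hand, Lemma~\ref{lem:basis} shows that the coefficients
of the $e_m$ for normal $m$ reduce to a basis of the space of continuous
functions $\Gamma\to\FF_p$. So no nonzero function in this space vanishes on the
image of $Z$, and the map $Z\to\Gamma$ is surjective. If the image of $g(a)$ is
in $1+I^k$, then $g(a)-1$ is in $R_k+\gotha$, and Lemma~\ref{lem:basis} yields
$a_ww\in R_k$ for all $w$. By \eqref{eq:power} and Lemma~\ref{lem:weights}, we
find $g(a)\in F_k$.

We now show that $F_k$ maps into $\gamma_k(\Gamma)\Gamma^Q$. Take
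$g\in F_k\cap\gamma_l(F)$ with $l<k$. The part of length $l$ of $g-1$ is a
combination of the Lie polynomials of the Lyndon words $w$ of length $l$, say
with coefficients $b_w$. These polynomials are triangular, and membership of a
term in $R_k$ does not depend on the order of its letters, so we have
$b_ww\in R_k$. For each $w=x_1\cdots x_l$ with $b_w\ne0$, choose an allocation
$j$ of degree $k$ for $b_ww$. In the commutator $[w]$, raise the $i$-th entry to
the power $q_{x_i}^{j_i}$, raise the result to the power
$b_w/\prod_iq_{x_i}^{j_i}$, and call this element $h_w$. It is congruent to
$[w]^{b_w}$ modulo $\gamma_{l+1}(F)$, and it lies in $F_k$ by
\eqref{eq:commutator} and \eqref{eq:power}. The relations $r_x$ show that the
$i$-th entry now maps into $\gamma_{1+j_i}(\Gamma)$. Thus $h_w$ maps into
$\gamma_k(\Gamma)$ if $j_0=0$, and into $\Gamma^Q$ if $j_0>0$. Dividing $g$ by
the product of the $h_w$, we obtain an element of $F_k\cap\gamma_{l+1}(F)$, and
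we conclude by descending induction on $l$.
\end{proof}

\section{Finding adapted presentations}
\label{S:finding}
We return to a number field $K$ that is ordinary at $p$. For a finite set $S$ of
places, $G_S$ denotes the Galois group of the maximal pro-$p$-extension of $K$
unramified outside $S$. If $K$ does not contain $\mu_p$, all references to $v_0$
below are to be ignored.

Let $S_0$ be a finite set of places that contains those over $p$ and $\infty$
and generates the class group. We also assume that an element of $K^*$ is a
$p$-th power as soon as it is a $p$-th power at all places in $S_0$ and has all
its valuations divisible by $p$. Every sufficiently large $S_0$ has these
properties. For $S\supset S_0$, the map
$$
H^2(G_S,\FF_p)\longrightarrow\bigoplus_{v\in S\cap P,\ v\ne v_0}H^2(G_v,\FF_p)
$$
is then injective, and therefore the relations of a minimal presentation of
$G_S$ are generated by the local relations at the places in this sum
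\cite[Theorems 6.11, 11.3 and 11.4]{Koch}. We put
$\Sigma=(S_0\cap P)\setminus\{v_0\}$.

Let $C\subset K^*/K^{*p}$ be the group of classes that become $p$-th powers in
$K(\mu_{p^\infty})$. It is trivial if $\mu_p\not\subset K$. Otherwise, it is
generated by a root of unity, except that for $p=2$ and $i\notin K$ it may be a
group $\langle-1,\alpha\rangle$ of order $4$, with $K(\sqrt\alpha)$ the first
layer of the cyclotomic $\Zee_2$-extension. It injects into $K_v^*/K_v^{*p}$ at
every undecomposed place $v$. We take $Q=p^N\ge4$ so large that it is divisible
by $q_v$ for all $v\in\Sigma$, and that the elements of $C$ become $p$-th powers
in $K(\mu_Q)$. A prime outside $S_0$ that splits completely in $K(\mu_Q)$ is
called \emph{auxiliary}.

Write $H_v=H^1(G_v,\FF_p)=\Hom(K_v^*,\FF_p)$. The group $H^2(G_v,\FF_p)$ vanishes
for $v\notin P$. For $v\in P$ we fix an isomorphism $\inv_v$ from this group to
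$\FF_p$, and the cup product is a perfect pairing on $H_v$. If $K$ contains
$\mu_p$, we take for $\inv_v$ the local invariants of class field theory, so that
they add up to $0$ on global classes. Unramified characters are orthogonal to
each other, and we have $\theta\cup\theta=0$ whenever $\theta(-1)=0$.

Our first lemma is a standard argument, of the kind used by Gras and
Munnier~\cite{GM}.

\begin{lemma}
\label{lem:oneprime}
Let $S\supset S_0$ be finite, and let $\theta_v\in H_v$ for $v\in S$ satisfy
$\sum_v\theta_v(c)=0$ for all $c\in C$. Then for infinitely many auxiliary primes
$w\notin S$, there is a character $G\to\FF_p$ that restricts to $\theta_v$ at
each $v\in S$, is ramified at $w$, and is unramified outside $S\cup\{w\}$. We may
moreover prescribe the Frobenius of $w$ in a finite abelian extension $M/K$ in
each of the following cases:
\begin{enumerate}
\item $M/K$ has degree $p$ and ramifies at a prime outside $S$;
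\item $\mu_p\not\subset K$, and the prescribed element is trivial on
$M\cap K(\mu_Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the group of $S$-units modulo $p$-th powers. It contains $C$, and
Kummer theory identifies the Galois group of $K(\mu_Q,E^{1/p})$ over $K(\mu_Q)$
with $\Hom(E/C,\mu_p)$. Fix an isomorphism $\mu_p\cong\FF_p$. By the Chebotarev
density theorem, there are infinitely many auxiliary $w$ having a $p$-th power
residue character that restricts to $-\sum_v\theta_v$ on $E$. Together with the
$\theta_v$, it defines a character of
$\prod_{v\in S}K_v^*\times\prod_{v\notin S}\mathcal O_v^*$ that is trivial on the
$S$-units. This is an idele class character with the required properties.

In case (1), the field $M$ is linearly disjoint from $K(\mu_Q,E^{1/p})$, which is
unramified outside $S$. In case (2), the group $\Gal(K(\mu_Q)/K)$ acts on
$\Hom(E,\mu_p)$ by a nontrivial character, so $M\cap K(\mu_Q,E^{1/p})$ is
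contained in $K(\mu_Q)$.
\end{proof}

Let $P_p$ be the set of places over $p$ in $P$. For $v\in P_p$, the space $H_v$
has dimension $[K_v:\Que_p]+2$. We let $W_v\subset H_v$ be the hyperplane of
characters that kill $x_v$, and put
$$
W=\Bigl\{(\theta_v)\in\bigoplus_{v\in P_p}W_v:\ \sum_v\theta_v(c)=0\text{ for all }c\in C\Bigr\}.
$$

\begin{lemma}
\label{lem:wild}
There is an element $(\xi_v)\in W$ for which the linear forms
$\lambda_v(\theta)=\inv_v(\xi_v\cup\theta_v)$, with $v\in P_p$, are linearly
independent on $W$.
\end{lemma}

\begin{proof}
The form $\lambda_v$ is nonzero on $W_v$ if $\xi_v$ is not on the line
$W_v^\perp$. Such $\xi_v\in W_v$ exist, as $W_v$ has dimension at least $2$. This
proves the lemma if $C$ is generated by a root of unity, since we then have
$W=\bigoplus_vW_v$.

Now suppose $p=2$ and $C=\langle-1,\alpha\rangle$ has order $4$. Let $\chi_{-1}$
and $\chi_\alpha$ be the corresponding quadratic characters. As $\chi_\alpha$
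lifts to a character with values in $\Zee_2$, it lies in each $W_v$, and it is
orthogonal to both $\chi_{-1}$ and itself. The hyperplane $W$ is the kernel of
$\sum_va_v$, with $a_v(\theta)=\theta_v(\alpha)=\inv_v(\chi_\alpha\cup\theta_v)$.
At an undecomposed place, $W_v^\perp$ is spanned by $\chi_{-1}$, and $a_v$ is
nonzero on $W_v$. It suffices to find $(\xi_v)\in W$ with $\xi_v\notin W_v^\perp$
for all $v$ and $\xi_{v_0}\notin\langle\chi_{-1},\chi_\alpha\rangle$, because
$\sum_va_v$ is then not in the span of the $\lambda_v$.

If $v_0$ has degree at least $3$, we choose $\xi_{v_0}$ last. At least $8$
elements of $W_{v_0}$ have the required value of $a_{v_0}$, and at most $4$ are
excluded. Otherwise there is a second undecomposed place $v_1$. We then take
$\xi_{v_0}$ with $a_{v_0}(\xi)=1$, and choose $\xi_{v_1}$ last, equal either to
$\chi_\alpha$ or to an element with $a_{v_1}(\xi)=1$.
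\end{proof}

For $S\supset S_0$, let $H(S)$ be the group of characters $G_S\to\FF_p$ that kill
$x_v$ for all $v\in\Sigma$.

\begin{lemma}
\label{lem:cup}
There are a finite set $S$, obtained by adding auxiliary primes to $S_0$, and a
subspace $\Theta\subset H(S)$ with the following properties.
\begin{enumerate}
\item The elements $x_v$ with $v\in\Sigma$ are independent in $G_S^\ab/p$.
\item For every tame $v\in\Sigma$, some $\theta\in\Theta$ has $\theta(s_v)\ne0$.
\item The cup product of any two elements of $\Theta$ vanishes at all places.
\item The cup products $\theta\cup\psi$ with $\theta\in\Theta$ and $\psi\in H(S)$
span the sum of the groups $H^2(G_v,\FF_p)$ for
$v\in(\Sigma\cap P_p)\cup(S\setminus S_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:oneprime}, there are characters $\psi_0$ and $\psi_1$ that are
trivial at the places of $S_0$ and ramify exactly at distinct auxiliary primes
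$w_0$ and $w_1$. Let $\Psi$ be their span. Apply the same lemma to each of the
finitely many families $(\theta_v)_{v\in S_0}$ that it allows, choosing every
time a new prime $w$ with $\psi_0(\Frob_w)\ne0$. Let $S_1$ consist of $S_0$,
$w_0$, $w_1$ and these primes. Any family of local characters at the places of
$\Sigma$ can be completed to an allowed family by a suitable choice at $v_0$. So
(1) holds for all $S\supset S_1$.

Every element of $W$ is the restriction of a character in $H(S_1)$, so the forms
$\lambda_v$ of Lemma~\ref{lem:wild} are independent on $H(S_1)$. They vanish on
$\Psi$. For each $u\in S_1\setminus S_0$, the restriction of $\Psi$ to $H_u$ is
nonzero, so there is $\eta_u\in H_u$ for which
$\lambda_u(\psi)=\inv_u(\eta_u\cup\psi)$ does not vanish on $\Psi$. Thus
$\lambda_u$ and the $\lambda_v$ with $v\in P_p$ are independent on $H(S_1)$.

We now run through the primes $u\in S_1\setminus S_0$, and add a new prime $w_u$
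for each of them. At each step, we apply Lemma~\ref{lem:oneprime} to the set of
all places obtained so far. We prescribe $\xi_v$ at $v\in P_p$, a nonzero
unramified character at every tame $v\in\Sigma$, the character $\eta_u$ at $u$,
and $0$ at all other places. This is allowed, because elements of $C$ are $p$-th
powers at $u$ and have valuation divisible by $p$ at tame places. We obtain a
character $\theta_u$ that is ramified at $w_u$. Let $S$ be the final set, and
$\Theta$ the span of the $\theta_u$. Then $\Theta$ is contained in $H(S)$, and
(2) holds.

By construction, $\theta_u\cup\theta_u$ vanishes everywhere, and the product of
$\theta_u$ with an earlier character $\theta_{u'}$ vanishes outside $w_u$. For
$\psi\in H(S_1)$, the product $\theta_u\cup\psi$ has invariant $\lambda_v(\psi)$
at $v\in P_p\cup\{u\}$, and it vanishes at all other places except $w_u$. Call
its invariant at $w_u$ $\nu_u(\psi)$; it is a fixed nonzero multiple of
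$\psi(\Frob_{w_u})$. Properties (3) and (4) will follow from two statements: that
$\theta_u\cup\theta_{u'}$ vanishes at $w_u$, and that $\nu_u$, $\lambda_u$ and the
$\lambda_v$ with $v\in P_p\setminus\{v_0\}$ are independent on $H(S_1)$.

If $K$ contains $\mu_p$, both statements follow from the reciprocity law, which
gives $\nu_u=-\lambda_u-\sum_{v\in P_p}\lambda_v$. If it does not, we arrange them
when choosing $w_u$. Take a nonzero $\psi\in\Psi$ with $\lambda_u(\psi)=0$.
Looking at ramification at the primes $w_{u'}$, $w_0$ and $w_1$, we see that
$\psi$ is not in the span of the earlier $\theta_{u'}$ and the characters of
$\Gal(K(\mu_Q)/K)$. By Lemma~\ref{lem:oneprime}(2), we can take $\Frob_{w_u}$ in
the kernel of all of the latter characters, but not in the kernel of $\psi$. This
yields both statements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $S_0$ and $Q$ as above, and $S$ as in Lemma~\ref{lem:cup}. By property (1),
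the $\tau_v$ with $v\in\Sigma$ are part of a minimal set of generators of $G_S$.
They will be our marked letters. We choose the other generators such that their
dual characters form a basis of $H(S)$ that contains a basis of $\Theta$. The
letters belonging to $\Theta$ form $U$, and the remaining ones form $V$. The
relations of $G_S$ are generated by the local relations at $\Sigma$, which are
tame, real or wild, and by the tame relations at the primes of $S\setminus S_0$,
which lie in $F^Q[F,F]$ and are taken to be auxiliary. For the letter $x$ of
$v\in\Sigma$, the element $\rho_x$ maps to $\rho_v$.

Property (2) is condition (A1). Up to a unit that depends only on $v$, the
coefficient modulo $p$ of a word $xy$ in the local relation at $v$ is the
invariant at $v$ of the cup product of the characters dual to $x$ and $y$
\cite[(3.9.13)]{NSW}. So properties (3) and (4) give (A2), and the presentation
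is adapted.

Let $J_0\subset J$ be the ideal generated by the elements \eqref{eq:relation}
with $v,w\ne v_0$, and suppose that $z\in A^{\otimes k}$ lies in $\ker\kappa$ but
not in $J_0$. As $J_0$ is closed, there are $S_0$ and $n$ such that $z$ has
nonzero image in the quotient $B$ of $T(G_{S_0}^\ab)$ by $p^n$ and the image of
$J_0$. Take $Q$ divisible by $p^n$ and by $p^nq_v$ for all $v\in\Sigma$, and
consider
$$
\phi\colon\Zee_p\langle X\rangle\longrightarrow T(G_S^\ab)\longrightarrow B.
$$
It satisfies hypotheses (1) and (2) of Theorem~\ref{thm:relations}. The quadratic
part of the relation at $w\in S\setminus S_0$ lies in the ideal generated by
$Nw-1$ and the linear part of $\tau_w$, and $\phi$ kills both. So (3) holds as
well. Applying the theorem to a polynomial that lifts the image of $z$ in
$T(G_S^\ab)$, we find that $z$ vanishes in $B$. This contradiction proves
$J_0=J=\ker\kappa$.

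Finally, take $g\in G\cap(1+I^k)$. Every finite quotient of $G/\gamma_k(G)$ is a
quotient of $G_{S_0}$ of exponent dividing $Q$, for suitably large $S_0$ and $Q$.
By Theorem~\ref{thm:dimension}, applied to $G_S$, the element $g$ is trivial in
it. So $g$ lies in $\gamma_k(G)$.
\end{proof}

\begin{remark*}
For $p=2$ and $K$ equal to $\Que$ or to a quadratic field in which $2$ is inert,
the cup product vanishes on $W$, so Lemma~\ref{lem:wild} is false. We make no
claim about the $2$-part of $L(G_K)$ for these fields.
\end{remark*}

\section{Imaginary quadratic fields with isomorphic Lie rings}
\label{S:onabe}
Let $K=\Que(\sqrt{-\ell})$ for a prime $\ell\equiv7\bmod8$. Its class number $h$
is odd, and $2=\gothp\gothq$ splits. So $K$ is ordinary at every prime, and for
$p=2$ we take $v_0=\gothq$. For odd $p$, all places in $P$ are tame. We have
$A_K=\Khat^*/K^*$, with $\Khat^*$ the group of finite ideles, and $A_K$ contains
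$\bigl(\prod_v\mathcal O_v^*\bigr)/\{\pm1\}$ as a subgroup of index $h$.

Suppose that $A_K$ is the minimal group
$\Zhat^2\times\prod_{n\ge1}\Zee/n\Zee$. We first fix a decomposition of its
$p$-part
\begin{equation}
\label{eq:coordinates}
A=Y\times\prod_{w\in P,\ w\ne\gothq}\langle x_w\rangle,\qquad Y=\Zee_p^2.
\end{equation}
For $p=2$, we take as a basis of $Y$ the elements $5_\gothp$ and $5_\gothq$, where
$a_v$ denotes the image in $A$ of $a\in K_v^*$. For odd $p$, an element of $K^*$
that is everywhere locally a $p^n$-th power is a $p^n$-th power. So the product in
\eqref{eq:coordinates} is the closure of the torsion subgroup of $A$, and the
quotient by it is $\Zee_p^2$. By the Chebotarev density theorem, this quotient is
generated by uniformizers at two primes outside $P$ that do not divide $p$. We let
$Y$ be their span, and choose its first coordinate to be $p^{-1}$ times the
logarithm of the cyclotomic character. In both cases, the pro-$p$ part of the
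$p$-adic cyclotomic character is given in the coordinates \eqref{eq:coordinates}
by a formula that does not depend on $K$.

Let $K'=\Que(\sqrt{-\ell'})$ be a second field of the same kind, and use accents
for the objects attached to it.

\begin{lemma}
\label{lem:match}
There are a bijection $v\mapsto v'$ between the tame places of $K$ and $K'$ with
$q_v=q_{v'}$, and choices of the generators $x_v$ and $x_{v'}$, such that the
isomorphism $\varphi\colon A\to A'$ given by the coordinates
\eqref{eq:coordinates} satisfies
\begin{equation}
\label{eq:match}
Nv\equiv Nv'\bmod q_v^2\qquad\text{and}\qquad
\varphi(s_v)\equiv s_{v'}\bmod q_vA'+\langle x_{v'}\rangle
\end{equation}
for all tame $v$.
\end{lemma}

\begin{proof}
For a finite set $S$ of tame places, let $A_S$ be obtained from
\eqref{eq:coordinates} by deleting the factors at the tame places outside $S$.
Suppose that we have matched finite sets $S$ and $S'$ such that \eqref{eq:match}
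holds for $\varphi\colon A_S\to A'_{S'}$. We show that the matching extends to any
tame place $v\notin S$. Doing this alternately for $K$ and $K'$ proves the lemma.

Put $q=q_v$, choose $x_v$, and let $b_ux_v$ be the component at $v$ of $s_u$, for
$u\in S$. We have $A/qA=\Khat^*/K^*\Khat^{*q}$. In this group, $s_u$ is
represented both by a uniformizer at $u$ and by the idele formed from its
components in \eqref{eq:coordinates}. Up to $q$-th powers, the quotient of these
two ideles is an element $\varpi_u\in K^*$. Modulo $q$, its valuation is $1$ at
$u$ and $0$ at the other places of $P$. Its class in $A_w/qA_w$, for tame
$w\ne u$, is the negative of the component of $s_u$ at $w$. We define
$\varpi_{u'}\in K'^*$ in the same way.

Fix an isomorphism $\mu_q\cong\Zee/q\Zee$. We look for a prime $v'\notin S'$ of
$K'$ with a Frobenius element that
\begin{enumerate}
\item is trivial on $\mu_p$ and equals $\varphi(s_v)$ in $A'_{S'}/q^2A'_{S'}$;
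\item acts on $\varpi_{u'}^{1/q}$ by $-b_u\in\mu_q$, for all $u\in S$.
\end{enumerate}
Condition (1) implies $Nv'\equiv Nv\bmod pq^2$, so it gives $q_{v'}=q$ as well as
\eqref{eq:match} for $v$. If we take for $x_{v'}$ the generator with $q$-th power
residue symbol $1\in\Zee/q\Zee$, then (2) says that $s_{u'}$ has component
$b_ux_{v'}$ at $v'$. So \eqref{eq:match} remains true for all $u\in S$.

By the Chebotarev density theorem, $v'$ exists if the two conditions are
compatible. Condition (1) concerns an abelian extension of $K'$, and prescribes
the identity on $K'(\mu_q)$. The Kummer extension in (2) has group $\mu_q^S$ over
$K'(\mu_q)$, as one sees from its ramification. Its maximal subfield that is
abelian over $K'$ corresponds to a quotient of the coinvariants of $\mu_q^S$ under
$\Gal(K'(\mu_q)/K')$. For odd $p$ these are trivial, and we are done.

For $p=2$ they equal $\{\pm1\}^S$, and we must check that the quadratic character
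of $\varpi_{u'}$ has value $(-1)^{b_u}$ at $\varphi(s_v)$. The character $\chi$ of
$\varpi_u$ has this value at $s_v$, so it is enough to see that the two characters
correspond under $\varphi$. Now $\chi$ is nontrivial on $x_u$, and trivial on $Y$
and on the other tame $x_w$. At $\gothq$, the element $\varpi_u$ is a power of $5$
up to squares. The product formula for the Hilbert symbol $(\varpi_u,-1)$
therefore gives $\chi(x_\gothp)=(-1)^{(Nu-1)/2}$. The same description holds
over~$K'$.
\end{proof}

\begin{theorem}
\label{thm:onabe}
Let $\ell$ and $\ell'$ be primes with $\ell\equiv7\bmod8$ and
$\ell\equiv\ell'\bmod16$, and suppose that $K=\Que(\sqrt{-\ell})$ and
$K'=\Que(\sqrt{-\ell'})$ have minimal absolute abelian Galois group. Then the
graded Lie rings $L(G_K)$ and $L(G_{K'})$ are isomorphic.
\end{theorem}

\begin{proof}
Fix $p$, and take $\varphi$ from Lemma~\ref{lem:match}. For tame $v$, it maps
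$x_v$ to $x_{v'}$, and by \eqref{eq:tame} and \eqref{eq:match} it maps $\rho_v$ to
$\rho_{v'}$. For odd $p$, it therefore maps $J$ onto $J'$, and
Theorem~\ref{thm:main} yields $L(G)\cong L(G')$.

For $p=2$, we can omit $v_0=\gothq$, but we also have to match $\rho_\gothp$
modulo $2$. As this is the image of a fixed tensor over $K_\gothp=\Que_2$, it
suffices to match the elements $(-1)_\gothp$, $5_\gothp$ and $2_\gothp$ modulo
$2A$. The first two are matched by construction.

Let $\pi=(a+b\sqrt{-\ell})/2$ generate $\gothp^{3h}$. At $\gothq$, we have
$\pi\equiv\pi+\bar\pi=a\bmod8$, so $a$ is odd. We choose the sign of $\pi$ such
that $a\equiv5^e\bmod8$ with $e\in\{0,1\}$. The equation $a^2+\ell b^2=2^{3h+2}$
shows that $b$ is odd and that $2$ is a square modulo every prime dividing $b$.
This gives $b^2\equiv1\bmod16$ and $a^2\equiv-\ell\bmod16$, so $e$ depends only on
$\ell\bmod16$. Let $\chi\colon A\to\FF_2$ be the quadratic character of $\pi$.
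From $\pi\bar\pi=2^{3h}$ and $\sum_v\pi_v=0$, we obtain
$$
2_\gothp\equiv\pi_\gothp+\bar\pi_\gothp
\equiv e\,(5_\gothp+5_\gothq)+\sum_{w\text{ tame}}\chi(s_w)\,x_w\ \bmod 2A.
$$
The character $\chi$ ramifies only at $\gothp$, so it kills $5_\gothq$ and all
tame $x_w$, and by the product formula also $x_\gothp$. It does not kill
$5_\gothp$, as $\pi$ has odd valuation at $\gothp$. So $\chi$ and $\chi'$
correspond under $\varphi$, and \eqref{eq:match} gives $\chi(s_w)=\chi'(s_{w'})$.
We conclude that $\varphi$ matches $2_\gothp$ modulo $2$, as required.
\end{proof}

By \cite[Theorem 4.1 and Table 1]{AS}, the field $\Que(\sqrt{-\ell})$ has minimal
absolute abelian Galois group for $\ell=7,23,71,103$ and for $\ell=31,47,79,127$.
Theorem~\ref{thm:onabe} applies within each of these two lists. If the conjecture
of \cite{AS} holds within the primes $\ell\equiv7\bmod16$, then infinitely many
number fields have the same Lie ring as $\Que(\sqrt{-7})$. For the $2$-part this
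is unconditional, since our argument for $p=2$ only uses that $h$ is odd: All
fields $\Que(\sqrt{-\ell})$ with $\ell\equiv7\bmod16$ prime have maximal pro-$2$
Galois groups with isomorphic Lie rings.

\end{document}
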